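\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Hev}{\mathrm{H}^{\mathrm{ev}}}

\begin{document}

\title{Deformations of rational threefolds are birationally bounded}
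\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the smooth projective complex threefolds which can be reached from $\bP^3$ by birational maps and smooth projective deformations form a birationally bounded class. Thus rationality is deformation invariant in dimension $3$ with at most finitely many families of exceptions, up to birational equivalence. It follows that in a smooth projective family of threefolds, the rational fibers sweep out subvarieties whose codimension is bounded by an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

The rational fibers of a smooth projective family of complex varieties are parameterized by a countable union of closed subsets. This is a theorem of Kontsevich and Tschinkel~\cite{KT}, which followed work of Nicaise and Shinder~\cite{NS}. Totaro~\cite{totaro} and Perry~\cite{perry} had shown that it cannot be extended to fibers with terminal singularities in dimension at least~$4$. For curves and surfaces, one rational fiber forces all fibers to be rational. Hassett, Pirutka, and Tschinkel~\cite{HPT} showed that this fails for fourfolds. The remaining case is a long-standing problem.

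\begin{question}
\label{question}
In a smooth projective family of complex threefolds over a connected base, if one fiber is rational, are all of them?
\end{question}

For stable rationality the answer is no~\cite{HKT}. For rationality, the minimal model program in families of Koll\'ar and Mori~\cite{KM} divides the question into three cases: Fano threefolds, conic bundles, and del Pezzo fibrations. Terminal Fano threefolds are bounded~\cite{KMMT}. Conic bundles were recently treated by Cavenaghi, Katzarkov, Pomerleano, and Zhang~\cite{CKPZ}, who proved Shokurov's rationality criterion using a deformation invariant obstruction from~\cite{KKPY, cai}. This leaves del Pezzo fibrations of degree at most $3$. They form an unbounded class, and the ones produced by the minimal model program can have arbitrarily complicated terminal singularities.

We show that, all the same, only finitely many families can matter. Let $\cC$ be the smallest class of smooth projective threefolds which contains $\bP^3$ and is closed under birational equivalence and under deformation in smooth projective families over connected bases. Question~\ref{question} asks whether every member of $\cC$ is rational.

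\begin{theorem}
\label{main-theorem}
There is a projective morphism $\cU \to H$ of schemes of finite type over $\bC$ such that every member of $\cC$ is birational to a fiber. More precisely, an irrational member of $\cC$ is birational to one of the following:
\begin{enumerate}
\item A terminal $\bQ$-factorial Fano threefold of Picard number $1$.
\item A del Pezzo fibration over $\bP^1$ of degree at most $3$, taken from a fixed birationally bounded class.
\end{enumerate}
\end{theorem}

The deformation space of a rational threefold can have arbitrarily large dimension. The theorem implies that rationality persists in all but boundedly many directions.

\begin{corollary}
\label{corollary}
There is a constant $c$ with the following property. Let $\cW \to T$ be a smooth projective family of threefolds over an irreducible variety, with $W_0$ rational for some $0 \in T$. Then $0$ lies on a closed subvariety of codimension at most $c$ over which all fibers are rational.
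\end{corollary}

Here is the idea for del Pezzo fibrations. Suppose the fibers $W_t$ are birational to such fibrations, with generic fibers $S_t$ over $\bC(\bP^1)$. If $W_0$ is rational, the boundedness of Sarkisov links, used as in~\cite{BLZ}, shows that $S_0$ has \emph{some} model in a bounded family. But this need not be the model which deforms with $W_0$. That model may have many singular points which are artifacts for $S_0$, and we must prevent them from turning into true degenerations of $S_t$. We do so with an integer $N(S_t)$ read off from the quantum cohomology of curves in the fibers. It is independent of the model by Iritani's blowup formula~\cite{iritani}. It is independent of $t$ because the fibrations admit a simultaneous resolution, which we deduce from work of H.-K.~Chen~\cite{chen}. The main point is that $N(S)$ bounds the number of places where $S$ degenerates. We prove this without classifying the degenerations, by transplanting each one into a conic bundle and applying~\cite{CKPZ}. The use of local factors of quantum cohomology as birational invariants comes from~\cite{KKPY, cai}, and a vertical quantum product (over a surface) is already used in~\cite{CKPZ}.

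We do not answer Question~\ref{question}: the finitely many families in Theorem~\ref{main-theorem} are not classified, and we do not decide whether any of them contains a counterexample.

\subsection*{Conventions}
The ground field is $\bC$, and cohomology has complex coefficients. Threefolds and resolutions are projective, and $\rho$ is the Picard number. Mori fiber spaces are terminal and $\bQ$-factorial. We write $\bD$ for a small disc around $0$, which we shrink without comment. We put $K = \bC(\bP^1)$. A \emph{model} of a smooth projective surface $S$ over $K$ is a smooth threefold $V$ with a morphism to $\bP^1$ whose generic fiber is $S$.

\section{Proof of Theorem~\ref{main-theorem}}

\subsection{Simultaneous resolution}

A resolution $\widetilde{Y} \to Y$ of a normal threefold is \emph{P-minimal} if its Picard number is as small as possible. We use the following results of H.-K.~Chen.

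\begin{theorem}[{\cite{chen}}]
\label{theorem-chen}
Let $Z$ be a terminal $\bQ$-factorial threefold and $Y$ a normal threefold.
\begin{enumerate}
\item \label{chen-1} $Z$ has a P-minimal resolution which is an isomorphism over its smooth locus.
\item \label{chen-2} If $Z \dashrightarrow Z'$ is a step of the minimal model program, then their P-minimal resolutions satisfy $\rho(\widetilde{Z}') \leq \rho(\widetilde{Z})$.
\item \label{chen-3} If $V \to Y$ is any resolution and $\widetilde{Y} \to Y$ is a P-minimal one, then $V \dashrightarrow \widetilde{Y}$ is a composition of maps over $Y$ of two kinds: smooth blowdowns, and maps between P-minimal resolutions of the two sides of a terminal $\bQ$-factorial flop over $Y$.
\end{enumerate}
\end{theorem}

Part~\eqref{chen-3} is~\cite[Theorem~1.2]{chen}; the factorization is over $Y$ because it is built from minimal model programs over $Y$. Parts~\eqref{chen-1} and~\eqref{chen-2} are established in the course of its proof. The resolution in~\eqref{chen-1} is a shortest feasible resolution in the sense of~\cite{jachen}, and~\eqref{chen-2} restates the inequalities for its length, the generalized depth.

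In this subsection we fix a smooth projective family $\cW \to \bD$ of rationally connected threefolds. All threefolds considered are birational to $W_0$ and have rational singularities. In particular they have $\rH^2(\cO) = 0$, so line bundles extend to their deformations. We also use the following fact~\cite[11.4]{KM}:
\begin{equation}
\label{blowdown}
\text{if } f \colon V \to Z \text{ has } Rf_*\cO_V = \cO_Z, \text{ then } f \text{ extends to every deformation of } V \text{ over } \bD.
\end{equation}

\begin{lemma}
\label{lemma-flop}
Let $Z \dashrightarrow Z^+$ be a terminal $\bQ$-factorial flop and $\cZ \to \bD$ a deformation of $Z$. Then there are a deformation $\cZ^+ \to \bD$ of $Z^+$, with $Z^+_t$ birational to $Z_t$, and a bijection $z \mapsto z^+$ between the singular points of $Z$ and $Z^+$, such that the analytic germs $(\cZ, z)$ and $(\cZ^+, z^+)$ are isomorphic over $\bD$.
\end{lemma}

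\begin{proof}
By~\cite[11.10]{KM} the flop extends to $\cZ \to \cY \leftarrow \cZ^+$. The two sides are the small modifications of $\cY$ on which a Weil divisor $D$, respectively $-D$, is relatively ample. To compare their singularities we repeat the proof of~\cite[Theorem~2.4]{kollar} with the parameter $t$. Near the image of a flopping curve, $\cY$ is the quotient by $\mu_r$ of a hypersurface in $\bC^4 \times \bD$. By the classification of terminal singularities, in suitable semi-invariant coordinates there are two cases.

In the first case the equation is $x^2 = f(y,z,w,t)$. The involution $x \mapsto -x$ descends to $\cY$ and takes $D$ to $-D$, up to a $\bQ$-Cartier divisor. It therefore lifts to a local isomorphism between $\cZ$ and $\cZ^+$.

In the second case the equation is $xy = f(z^r,w,t)$, with weights $(a,-a,1,0)$. The local class group of the hypersurface is generated by the divisors $x = f_i = 0$, for $f_i$ the prime factors of $f$. Group and order these factors by their coefficients in $D$. This gives a factorization $f = g_1 \cdots g_k$ into invariant functions, and $\cZ$ is covered by the charts $\{x_jy_j = g_j\}/\mu_r$, where
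\begin{equation*}
x_j = x/(g_1 \cdots g_{j-1}), \qquad y_j = y/(g_{j+1} \cdots g_k).
\end{equation*}
Replacing $D$ by $-D$ reverses the order of the $g_j$ and gives isomorphic charts. The only possible singular points on the exceptional curves are the origins of these charts.
\end{proof}

Call a smooth threefold $V$ \emph{good} if it is the central fiber of a smooth projective family $\cV \to \bD$ with $V_t$ birational to $W_t$ for all $t$. By~\eqref{blowdown}, a smooth blowdown of a good threefold is good. For $Z$ terminal and $\bQ$-factorial, put $g(Z) = \rho(\widetilde{Z}) - \rho(Z)$.

\begin{lemma}
\label{lemma-good}
Let $Z$ be terminal and $\bQ$-factorial, and let $Z \dashrightarrow Z^+$ be a flop or the identity. Then $g(Z) = g(Z^+)$. If one P-minimal resolution of $Z$ is good, then so is every P-minimal resolution of $Z^+$.
\end{lemma}

\begin{proof}
Let $V \to Z$ be as in Theorem~\ref{theorem-chen}\eqref{chen-1}. Since $Z$ is $\bQ$-factorial, some exceptional divisor on $V$ is ample over $Z$. Copying $V \to Z$ near each singular point, by means of Lemma~\ref{lemma-flop}, we get a projective resolution $V^+ \to Z^+$ with the same number of exceptional divisors. By symmetry $g(Z) = g(Z^+)$, and $V^+$ is P-minimal. If $V$ is good, we can extend $V \to Z$ to $\cV \to \cZ$ by~\eqref{blowdown} and do the copying in the family. Then $V^+$ is good.

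So for each value of $g(Z)$ it suffices to treat the identity, which we do by induction on $g(Z)$. The case $g(Z) = 0$ is trivial. In general, join two P-minimal resolutions of $Z$ by a chain as in Theorem~\ref{theorem-chen}\eqref{chen-3}. Maps of the second kind preserve the Picard number, as we just saw, so there are no blowdowns and every member of the chain has Picard number $\rho(\widetilde{Z})$. If $Z' \dashrightarrow Z''$ is one of the flops, then $Z' \to Z$ is not an isomorphism. Hence $\rho(Z') > \rho(Z)$ and $g(Z') < g(Z)$. By induction, goodness passes along the chain.
\end{proof}

\begin{proposition}
\label{proposition-resolution}
Let $X \to B$ be a Mori fiber space obtained from $W_0$ by the minimal model program. Then $X$ has a good resolution which is an isomorphism over its smooth locus.
\end{proposition}

\begin{proof}
We show that at each step $Z \dashrightarrow Z'$ of the program, if $Z$ has a good resolution then all P-minimal resolutions of $Z'$ are good. Let $Z \to Y$ be the extremal contraction. By Theorem~\ref{theorem-chen}\eqref{chen-3} and Lemma~\ref{lemma-good}, all P-minimal resolutions of $Y$ are good. The minimal model program over $Y$ of any resolution of $Y$ ends with $Z'$. So by Theorem~\ref{theorem-chen}\eqref{chen-2}, a P-minimal resolution of $Z'$ is also one of $Y$. We conclude by Theorem~\ref{theorem-chen}\eqref{chen-1}.
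\end{proof}

\subsection{Quantum cohomology}

For a smooth projective variety $V$, consider the big quantum product $\star$ with Novikov variables $Q^\beta$ and formal parameter $\tau \in \Hev(V)$. We extend scalars to the algebraic closure of the fraction field of the coefficient ring. Then $\Hev(V)$ is a product of local algebras, and we let $r(V)$ be the largest of their dimensions.

If $\widetilde{V} \to V$ is the blowup of a smooth subvariety $Z$ of codimension $e$, Iritani~\cite[Theorem~1.1 and Corollary~1.2]{iritani} constructs an isomorphism of quantum connections which induces a parity preserving isomorphism of quantum cohomology rings
\begin{equation}
\label{iritani}
\rH^*(\widetilde{V}) \cong \rH^*(V) \times \rH^*(Z)^{e-1}.
\end{equation}
This involves an invertible change of parameters and an injective extension of the coefficient rings of $V$ and $\widetilde{V}$, which do not affect ranks or dimensions of local factors (cf.~\cite[\S2.3]{CKPZ}). Points and curves have $\dim \Hev \leq 2$. So by weak factorization~\cite{AKMW} and the deformation invariance of Gromov--Witten invariants, $\max(r(V),2)$ is a birational and deformation invariant of threefolds (cf.~\cite{cai}). In particular, $r(V) \leq 2$ for $V \in \cC$.

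\begin{theorem}[{\cite[Theorem~3.1]{CKPZ}}]
\label{theorem-conic}
Let $V \to R$ be a standard conic bundle over a smooth projective rational surface, with discriminant $\Delta$. If $2K_R + \Delta$ is nef, then $r(V) \geq \rho(R) + 2$.
\end{theorem}

Now let $\pi \colon V \to \bP^1$ be a model of a geometrically rational surface $S$ over $K$. Let $i \colon G \to V$ be a general fiber and $F \in \rH^2(V)$ its class. The \emph{vertical} product is obtained from $\star$ by setting $Q^\beta = 0$ whenever $F \cdot \beta > 0$. From now on products are vertical, and taken over the algebraic closure $\bK$ of the fraction field of the resulting coefficient ring. We get an algebra $A = \Hev(V) \otimes \bK$ and an $A$-module $M = \rH^*(V) \otimes \bK$.

A vertical stable map lies in a single fiber. So for any open set $O \subset \bP^1$ in the classical topology, the stable maps over $O$ define a product on $\rH^*(\pi^{-1}O)$, by proper pushforward along an evaluation map. Restriction maps are ring homomorphisms. For $v \in \bP^1$, taking $O$ to be a small disc gives a product on the cohomology of the fiber $V_v$. Define ideals
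\begin{equation*}
J = \ker\bigl(A \to \Hev(G) \otimes \bK\bigr), \qquad J_v = \ker\bigl(\Hev(V_v) \to \Hev(G)\bigr) \otimes \bK,
\end{equation*}
and, for $k \gg 0$, integers
\begin{equation*}
N(V) = \dim M/J^kM, \qquad n_v(V) = \dim J_v/J_v^k.
\end{equation*}
Clearly $N(V)$ is constant in smooth projective families of morphisms to $\bP^1$.

Let $L^q$ be the direct image to $\bP^1$ of the local system $R^q\pi_*\bC$ on the smooth locus of $\pi$. It is zero for odd $q$. The decomposition theorem~\cite{BBD} says that $R\pi_*\bC$ is the direct sum of the $L^q[-q]$ and a complex with finite support. Let $\iota$ be the dimension of the monodromy invariants in $\Hev(G)$. We deduce the following.
\begin{itemize}
\item The image $U_v$ of $\Hev(V) \to \Hev(V_v)$ is the preimage of the global monodromy invariants, and $\dim A/J = \iota$.
\item The map $J \to \bigoplus_v J_v$ is surjective, with kernel of dimension $\iota$.
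\end{itemize}
By the divisor axiom, $F \star \gamma = F \cup \gamma = i_*i^*\gamma$. The intersection form is nondegenerate on the invariants, so $J$ is the annihilator of $F$. Hence $FA$ has dimension $\iota$, and we have an exact sequence
\begin{equation}
\label{sequence}
0 \to FA \to J \to \textstyle\bigoplus_v J_v \to 0.
\end{equation}
The ideal $J^k$ is generated by an idempotent of $J$, so it meets $FA$ trivially. Therefore
\begin{equation}
\label{even-count}
\dim A/J^k = 2\iota + \textstyle\sum_v n_v(V).
\end{equation}

\begin{lemma}
\label{lemma-N}
The following hold:
\begin{enumerate}
\item \label{N-local} Let $V'$ be a model of another surface. Suppose the germs of $V$ along $V_v$ and of $V'$ along $V'_{v'}$ belong to a connected family of smooth germs, projective over a disc and smooth over the punctured disc, with constant central fiber. If $U_v \subset U'_{v'}$, then $n_{v'}(V') \leq n_v(V)$.
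\item \label{N-birational} The numbers $N(V)$ and $n_v(V)$ do not depend on the model, so we write them as $N(S)$ and $n_v(S)$. If $\widetilde{S}$ is the blowup of $S$ at a closed point, then $N(\widetilde{S}) \geq N(S)$.
\item \label{N-lower} $N(S) \geq h^1(\bP^1, L^2) + \sum_v n_v(S)$.
\item \label{N-upper} If $n_v(S) = 0$ for all $v$, then $r(V) \leq 2\dim \rH^*(G) + \max_v \dim J_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{N-local} The product on $\Hev(V_v)$ depends on $\tau$ only through its image in $U_v$, and $\dim J_v^k$ is the rank of a matrix built from the structure constants. Choose an integral class $\omega \in U_v$ which is ample on $V_v$. By the divisor axiom, $Q^\beta$ always occurs together with $e^{\tau \cdot \beta}$. So for both $V$ and $V'$, the rank is unchanged if we replace $Q^\beta$ by $q^{\omega \cdot \beta}$ for a single variable $q$. By deformation invariance of the virtual class, the matrix for $V$ is then obtained from the one for $V'$ by restricting $\tau$ from $U'_{v'}$ to $U_v$. This cannot increase the rank.

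\eqref{N-birational} Set the nonvertical Novikov variables to zero in~\eqref{iritani}. The operator of the quantum connection attached to $F$ is $FQ\partial_Q + z^{-1}F \star$, and the derivation $FQ\partial_Q$ is now zero. So~\eqref{iritani} takes $F$ to $(F, F|_Z, \dots, F|_Z)$. Since $J$ is the annihilator of $F$, we get $N(\widetilde{V}) \geq N(V)$. If $Z$ lies in a fiber $V_v$, then $F|_Z = 0$, so both $N$ and $\dim A/J^k$ are unchanged. In this case $n_w$ is unchanged for $w \neq v$ by~\eqref{N-local}, hence so is $n_v$ by~\eqref{even-count}. Any two models of $S$ are related by such blowups and their inverses~\cite{AKMW}. For the last claim, choose a model in which the closure of the closed point is smooth.

\eqref{N-lower} The even part of $M/J^kM$ has dimension at least $\sum_v n_v$ by~\eqref{even-count}. Let $O \subset \bP^1$ be a nonempty affine open set over which $\pi$ is smooth. Then $\Hev(\pi^{-1}O)$ injects into $\Hev(G)$, so $J$, and hence $J^kM$, restricts to zero on $\pi^{-1}O$. The image of $\rH^3(V)$ in $\rH^3(\pi^{-1}O) = \rH^1(O, L^2)$ is $\rH^1(\bP^1, L^2)$. This bounds the odd part from below.

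\eqref{N-upper} Each $J_v$ is an idempotent ideal, so it has a unit element. These units give orthogonal idempotents of $A/FA$. So a primitive idempotent of $A$ acts nontrivially on at most one $J_v$. By~\eqref{sequence}, every local factor of $A$ has dimension at most $2\iota + \max_v \dim J_v$. This number therefore bounds the multiplicities of the eigenvalues of vertical multiplication by a general element of $\Hev(V)$. The vertical product is a specialization of the big product, and multiplicities cannot drop under specialization. So it also bounds $r(V)$.
\end{proof}

\subsection{Del Pezzo fibrations}

In this subsection, $S$ is a del Pezzo surface over $K$ of degree $d \leq 3$ and Picard number $1$. If the local monodromy at $v \in \bP^1$ is trivial, then $S$ splits over the completion $K_v$. It then has conic bundle structures over $\bP^1_{K_v}$, each with $n = 8-d \geq 5$ singular fibers.

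\begin{proposition}
\label{proposition-key}
Suppose the local monodromy at $v$ is trivial and $n_v(S) = 0$. Let $u_1, \dots, u_n \in \bP^1(K_v)$ be the points under the singular fibers of a conic bundle structure on $S_{K_v}$. Then the cross-ratio of any four of the $u_j$, in any order, is a unit at $v$.
\end{proposition}

\begin{proof}
Let $s$ be a coordinate on $\bP^1$ vanishing at $v$.

\emph{Step 1: approximating $S$ by a conic bundle over $K$.}
By~\cite[Theorem~5.6]{FLS}, the conic bundle $S_{K_v}$ is cut out in a $\bP^2$-bundle $\bF$ over $\bP^1$ by a symmetric $3 \times 3$ matrix of binary forms. The diagonal entries have degrees $(1,1,3)$, $(2,2,2)$, $(1,3,3)$ for $d = 3, 2, 1$ respectively, and the other degrees are the averages of these. Let $E$ be the complex vector space of all such matrices, and let $a \in E[[s]]$ define $S_{K_v}$. For integers $k$ and $m$, to be taken large in this order, put
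\begin{equation*}
a' = (a \bmod s^k) + s^k b,
\end{equation*}
where $b \in E[s]$ is general of degree $m$. This defines a surface $S'$ over $K$, and a hypersurface $Y \subset \bF \times \bP^1$ of degree $k+m$ in $s$. For $k \gg 0$ the surface $S'$ is del Pezzo. By Hensel's lemma it splits over $K_v$, with singular fibers over points $u_j'$ as close to the $u_j$ as we like.

Away from $s = 0$, Bertini's theorem shows that $Y$ is smooth and is a conic bundle over $\bP^1 \times \bP^1$ with smooth discriminant. The horizontal part of the discriminant meets every line $s = w$, so no such line with $w \neq 0$ is contained in it. Thus the fibers $Y_w$ for $w \neq 0$ are integral. For an integral fiber, $J_w$ vanishes in degree $4$, and hence in degree $2$ by duality. So $n_w(S') = 0$ for all $w \neq v$.

The curve $\widetilde{\Delta}$ parameterizing the components of singular conics is irreducible. Indeed, pairs consisting of an element of $E$ and a line in one of its conics form a vector bundle over the dual $\bP^2$-bundle of $\bF$, hence an irreducible variety. For distinct nonzero $s_1, s_2$, the affine linear map $b \mapsto (a'(s_1), a'(s_2))$ is onto $E \times E$. So the varieties $\widetilde{\Delta} \times \widetilde{\Delta}$ form a family whose generic member is irreducible, and this implies that the general $\widetilde{\Delta}$ is irreducible.

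\emph{Step 2: $n_v(S') = 0$.}
The anticanonical ring presents $S$ as a hypersurface $f = 0$ in the smooth locus of $P_K$, where $P$ is $\bP^3$, $\bP(1,1,1,2)$, or $\bP(1,1,2,3)$. We may assume the coefficients of $f$ are regular at $v$. Choose a resolution $\cP \to P \times \bP^1$ in which the closure $V$ of $S$ is smooth, and which is an isomorphism over the smooth locus of $P_K$. Near the fiber over $v$, the divisor of $f$ on $\cP$ is $V + D$, where $0 \leq D \leq \operatorname{div}(s^h)$ for some $h$. We take $h$ larger than the order of the discriminant of $f$ at $v$.

Zariski locally on the del Pezzo locus in $E$, an anticanonical equation can be chosen to depend algebraically on the matrix. The equation attached to $a$ differs from $f$ by a scalar and a graded change of coordinates over $K_v$, and these can be approximated over $K$. So for $k \gg 0$ the surface $S'$ has an equation $f'$ over $K$ with $f' \equiv f \pmod{s^{h+2}}$.

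Near the fiber over $v$, the divisor of $f + \lambda(f' - f)$ is $V^\lambda + D$, where $V^\lambda$ agrees with $V$ modulo $s^2$. Hence the $V^\lambda$ are smooth along their common central fiber, and by the choice of $h$ their nearby fibers are smooth. The germ $V^1$ extends to a model $V'$ of $S'$. Since $S$ has Picard number~$1$, its monodromy invariants are spanned by the unit, the canonical class, and the point class. These classes are also invariant for $S'$, so $U_v \subset U'_v$. Lemma~\ref{lemma-N}\eqref{N-local} gives $n_v(S') \leq n_v(S) = 0$.

\emph{Step 3: a standard model.}
Blow up $\bP^1 \times \bP^1$ over $s = 0$ until the formal sections $u_1, \dots, u_n$ are disjoint. Then, as long as possible, contract $(-1)$-curves over $s = 0$ which meet at most one of them. We obtain a smooth surface $R \to \bP^1$ on which the sections are still disjoint. If the fiber $R_v$ is irreducible, the proposition follows. So suppose it is reducible.

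For $k \gg 0$, the sections $u'_j$ meet $R_v$ in the same points as the $u_j$. So the closure $\Delta \subset R$ of the discriminant is smooth. Since $S'$ splits over $K_v$, its conic bundle has a section over $K_v$, and the Brauer class of the generic conic is unramified along the components of $R_v$. Its ramification curve on $R$ is thus $\Delta$, with irreducible double cover $\widetilde{\Delta}$. Hence $Y$ is birational over $R$ to a standard conic bundle with discriminant $\Delta$~\cite[\S3]{prokhorov}.

By construction, $2K_R + \Delta$ is nonnegative on the components of $R_v$, and it has degree $n - 4 > 0$ on a fiber $F_R$. Its numerical class has the form $D_0 + \alpha F_R$, where $D_0$ is independent of $m$ and $\alpha \to \infty$ as $m \to \infty$. Some $D_0 + \alpha_0F_R$ is big. It is then negative on only finitely many curves, and these are horizontal. So $2K_R + \Delta$ is nef for $m \gg 0$.

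\emph{Step 4: base change.}
Pull everything back along the cyclic cover $\bP^1 \to \bP^1$ of degree $\ell$ branched at two general points. The curve $\widetilde{\Delta}$ stays irreducible, because the two covers of $\bP^1$ have disjoint branch loci. So we get a standard conic bundle over a rational surface $R_\ell$ with $\ell$ reducible fibers. The class $2K_{R_\ell} + \Delta_\ell$ is the pullback of $2K_R + \Delta$ plus a nonnegative multiple of a fiber, so it is nef. By Theorem~\ref{theorem-conic} and birational invariance, the pullback $V'_\ell$ of $V'$ satisfies $r(V'_\ell) > \ell$.

On the other hand, all $n_w(V')$ vanish by Steps 1 and 2. The cover is \'etale over the singular fibers, and the monodromy invariants can only grow. So all $n_w(V'_\ell)$ vanish by Lemma~\ref{lemma-N}\eqref{N-local}. Then Lemma~\ref{lemma-N}\eqref{N-upper} bounds $r(V'_\ell)$ independently of $\ell$, a contradiction.
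\end{proof}

\begin{proposition}
\label{proposition-bounded}
For every integer $N_0$, the models of the surfaces $S$ with $N(S) \leq N_0$ form a birationally bounded class.
\end{proposition}

\begin{proof}
Let $\Sigma \subset \bP^1$ be the set of points $v$ where the local monodromy is nontrivial or $n_v(S) > 0$. By the Euler characteristic formula, $h^1(\bP^1, L^2) + 2(9-d)$ is the sum of the codimensions of the local invariants. So Lemma~\ref{lemma-N}\eqref{N-lower} gives $|\Sigma| \leq N_0 + 16$.

Let $C \to \bP^1$ be the Galois cover which splits $S$. Its group $\Gamma$ lies in the Weyl group $W(E_{9-d})$, and it is \'etale outside $\Sigma$. So the genus of $C$ and the size of the preimage $\Sigma_C$ of $\Sigma$ are bounded. Over $\bC(C)$, the surface $S$ is the blowup of $\bP^2$ at points
\begin{equation*}
(1:0:0), \quad (0:1:0), \quad (0:0:1), \quad (1:1:1), \quad (x_j : y_j : 1) \text{ for } 1 \leq j \leq 5-d.
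\end{equation*}
The lines through $(0:1:0)$ give a conic bundle with singular fibers over $\infty$, $0$, $1$, and the $x_j$. By Proposition~\ref{proposition-key}, each $x_j$ omits the values $0, 1, \infty$ outside $\Sigma_C$. By the Riemann--Hurwitz formula, it is constant or has degree at most $2g(C) - 2 + |\Sigma_C|$. The same holds for the $y_j$.

Marked del Pezzo surfaces of degree $d$ have a fine moduli space with coordinates $x_j, y_j$, and the Weyl group acts on the universal family. We have shown that $C$, the action of $\Gamma$, and the equivariant rational map from $C$ to this moduli space are bounded. A model of $S$ is birational to the quotient by $\Gamma$ of the pullback of the universal family, so these models are birationally bounded.
\end{proof}

\begin{lemma}
\label{lemma-sarkisov}
There is a constant $N_0$ such that if $N(S) > N_0$, then every Mori fiber space birational to a model of $S$ is a fibration over $\bP^1$ with generic fiber isomorphic to $S$, up to an automorphism of $\bP^1$.
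\end{lemma}

\begin{proof}
The surface $S$ is birationally rigid over $K$: every two-dimensional Mori fiber space birational to it is isomorphic to it~\cite{iskovskikh}. The minimal model program over $\bP^1$ gives a Mori fiber space with generic fiber $S$. By rigidity, a Sarkisov link over $\bP^1$ leads from one such space to another. So if the conclusion fails, the Sarkisov program produces a Mori fiber space $X \to \bP^1$ with generic fiber $S$ which has a link over a point. Then $X$ is isomorphic in codimension $1$ to a terminal threefold $Z$ with $-K_Z$ nef and big; see~\cite[\S\S3--4]{BLZ}. We bound $N(S)$ in this situation.

On a common resolution, the pullback of $-K_X$ minus the pullback of $-K_Z$ is effective, by the negativity lemma. Comparing volumes on a general fiber, we find that its strict transform $G_Z \subset Z$ satisfies $(-K_Z)^2 \cdot G_Z \leq d \leq 3$. The anticanonical model of $Z$ is a canonical Fano threefold, and these are bounded~\cite{KMMT}. By the inequality, the pencils induced on them by $X \to \bP^1$ are also bounded. So the graph of the pencil has a resolution $V \to \bP^1$ with $\dim \rH^*(V)$ at most an absolute constant $N_0$. By rigidity, the generic fiber of $V$ is an iterated blowup of a surface isomorphic to $S$. Lemma~\ref{lemma-N}\eqref{N-birational} gives $N(S) \leq N(V) \leq N_0$.
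\end{proof}

\subsection{Conclusion}

Fix $N_0$ as in Lemma~\ref{lemma-sarkisov}. Call a threefold \emph{large} if it is birational to a model of a del Pezzo surface $S$ over $K$ of degree at most $3$ and Picard number $1$ with $N(S) > N_0$. By that lemma, $\bP^3$ is not large.

\begin{lemma}
\label{lemma-large}
In a smooth projective family of rationally connected threefolds over a connected base, either all fibers are large or none is.
\end{lemma}

\begin{proof}
Any two points of the base are joined by a chain of curves. So it suffices to show that, for a family $\cW \to \bD$ and small $t$, the fiber $W_t$ is large if and only if $W_0$ is. Take $V_0 \to X \to B$ as in Proposition~\ref{proposition-resolution}, with its family $\cV \to \bD$. By~\eqref{blowdown}, the morphisms from $V_0$ to $X$ and to $B$ deform.

If $B$ is a point, then $V_t$ is birational to a small deformation of $X$. This is again a terminal $\bQ$-factorial Fano threefold of Picard number $1$; see~\cite[\S12]{KM} and~\cite{dFH}. If $B$ is a surface, then $V_t$ is fibered in rational curves over a surface. In both cases Lemma~\ref{lemma-sarkisov} shows that no fiber is large.

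If $B = \bP^1$, we get a family of morphisms $V_t \to \bP^1$. The singularities of $X$ are isolated, so the generic fiber $S_0$ is del Pezzo of Picard number $1$. The same holds for $S_t$, with the same degree, since its Picard number is the rank of $\rH^2(V_t) \to \rH^2(G_t)$. Moreover $N(S_t) = N(S_0)$. By Lemma~\ref{lemma-sarkisov}, $V_t$ is large exactly when this degree is at most $3$ and $N(S_t) > N_0$. This condition is independent of $t$.
\end{proof}

We now prove Theorem~\ref{main-theorem}. Let $W \in \cC$. Then $W$ is rationally connected and $r(W) \leq 2$, and $W$ is not large by Lemma~\ref{lemma-large}. Let $X \to B$ be a Mori fiber space birational to $W$.

If $B$ is a point, then $X$ lies in a bounded family by~\cite{KMMT}.

If $B$ is a surface, then $W$ is birational to a standard conic bundle over a rational surface. Such a threefold is rational, or birational to a smooth cubic threefold, or birational to a standard conic bundle with $2K_R + \Delta$ nef; see~\cite{prokhorov} and~\cite[\S4]{CKPZ}. The last case is excluded by Theorem~\ref{theorem-conic}, and a cubic threefold is Fano of Picard number~$1$.

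If $B = \bP^1$, the generic fiber $S$ has a Zariski dense set of $K$-points. If its degree is at least $5$, it is rational over $K$, so $W$ is rational. If its degree is $4$, blowing up a general $K$-point gives a conic bundle, and we are in the previous case. If its degree is at most $3$, then $N(S) \leq N_0$ because $W$ is not large, and Proposition~\ref{proposition-bounded} applies. \qed

\section{Proof of Corollary~\ref{corollary}}

Let $\cU \to H$ be as in Theorem~\ref{main-theorem}, and put $c = \dim H$. The pairs $(t,h)$ with $W_t$ birational to $U_h$ form a countable union of locally closed subsets of $T \times H$, and this union surjects onto $T$. So it contains an irreducible locally closed subvariety $T'$ which is dominant and quasi-finite over $T$.

Some irreducible component of $T' \times_H T'$ contains the diagonal and has dimension at least $2\dim T - c$. Let $Z \subset T \times T$ be the closure of its image. Then $Z$ is irreducible, contains the diagonal, and has dimension at least $2 \dim T - c$. The fibers $W_{t_1}$ and $W_{t_2}$ are birational for general $(t_1,t_2) \in Z$. Since birational types specialize in smooth proper families~\cite{KT}, this holds at every point of $Z$. The fiber of the first projection $Z \to T$ over $0$ has dimension at least $\dim T - c$ at $(0,0)$, and it parameterizes fibers birational to $W_0$. \qed

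\end{document}
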